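\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{algorithm}[theorem]{Algorithm}

\def\KK{\mathbb{K}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\Fbar{\overline{\mathbb{F}}_p}
\def\MM{\mathcal{M}}
\def\OO{\mathcal{O}}
\def\Pic{\operatorname{Pic}}
\def\Aut{\operatorname{Aut}}
\def\GL{\operatorname{GL}}
\def\Spec{\operatorname{Spec}}
\renewcommand{\phi}{\varphi}

\title{A Tits alternative for rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J26, 14C20, 14J50, 14E30, 14Q10}

\begin{document}

\begin{abstract}
We show that the rulings of any smooth rational surface accumulate
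either to at most two or to uncountably many rays, and that the second
case is a Zariski open condition, even over the integers.
It holds precisely if some specialization to a finite field carries a
non-abelian free group of automorphisms acting faithfully on the
Picard group. In this form, openness holds in every dimension.
As a first application, we obtain finite certificates for a Cox ring
not being finitely generated.
Moreover, we prove in every characteristic that no blow up of the plane
at ten or more Zariski general points is a Mori dream surface, and we
determine all sufficiently large point configurations that do give one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed
field and suppose that $\Pic(X)$ is free of finite rank.
The sections of all line bundles on $X$ form the \emph{Cox ring}
$$
\mathcal{R}(X) \ = \ \bigoplus_{L \in \Pic(X)} \Gamma(X,L),
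$$
and $X$ is a \emph{Mori dream space} if this algebra is finitely
generated~\cite{HuKe}.
When finite generation holds, it can be verified.
Hausen/Keicher/Laface~\cite[Algorithm~5.6]{HKL} compute the Cox ring of
a blow up by a procedure that stops exactly in this case, and they
treat the smooth rational surfaces of Picard number at most six.
Finite generation is known for all smooth rational surfaces with big
anticanonical class~\cite{TVV}, and it is characterized for those of
anticanonical Iitaka dimension one~\cite{ArLa}.

Failure of finite generation is harder to control.
The classical argument of Nagata~\cite{Na} needs points outside a
countable union of hypersurfaces, and so says little about a given
configuration.
Totaro's examples over finite fields~\cite{To} rely on special
fibrations, and the results of Lahyane/Harbourne~\cite{LaHa} rely on an
anticanonical curve.
In general, failure of finite generation is not an open condition.
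Answering a question of Choi, Li and Zhou, Lee/Nagaoka~\cite{LeNa} gave
a family of smooth rational surfaces with a dense set of Mori dream
fibers whose generic fiber is not one. For related phenomena under
reduction modulo primes, see~\cite{CLTU,GNW}.

Our aim is to show that, apart from a narrow class of exceptions, the
mechanism behind Nagata's examples is nevertheless open.
Let $X$ be any smooth rational surface and consider the fiber classes
of its rulings $X \to \PP_1$.
If there are infinitely many, then $X$ is not a Mori dream surface.
The main result, Theorem~\ref{thm:alt}, says that exactly one of two
things happens.
Either the rulings lie in finitely many orbits of a virtually abelian
group and accumulate to \emph{at most two} rays, or they contain an
orbit of a free group and accumulate to \emph{uncountably many} rays.
The second case is Zariski open in every family, including those of
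mixed characteristic, and over $\Fbar$ it is always caused by
automorphisms.
For automorphism groups, such a dichotomy is the Tits
alternative~\cite{Ti}, see also~\cite{Zh}.
In our situation, however, no group needs to act on $X$, and no
generality assumption is made.
For very general blow ups of the plane the Weyl group takes the place
of the automorphisms; see Cantat/Dolgachev~\cite{CaDo} for this
setting and de~Fernex~\cite{dF} for uncountably many extremal rays.

Our approach is to let $\GL_\varrho(\ZZ)$ act on a space of marked
varieties and to study the returns of an orbit to a bounded part of
that space.
The basic tool is Theorem~\ref{thm:thin} in Section~\ref{sec:return}.
Its proof uses that a measure on a Noetherian space concentrates at
generic points. This idea is taken from the work of Favre and Gignac on
the iteration of a single map~\cite{Gi}.
We combine it with averaging over orbits in the spirit of
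Benjamini/Schramm~\cite{BeSc}.

In Section~\ref{sec:marked} we deduce the openness statement,
Theorem~\ref{thm:open}. It holds for varieties of any dimension with
$H^1(X,\OO_X) = H^2(X,\OO_X) = 0$ and free Picard group.
Rational surfaces are the subject of Section~\ref{sec:surfaces}.

Section~\ref{sec:cert} is devoted to certificates.
By Theorem~\ref{thm:three}, three rulings of high degree pointing in
different directions force infinitely many.
Algorithm~\ref{algo:wild} is a counterpart to that of~\cite{HKL}: it
stops exactly in the second case of the alternative and then proves
that the Cox ring is not finitely generated.

In Section~\ref{sec:points} we turn to distinct points in the plane.
Theorem~\ref{thm:ten} replaces ``very general'' with ``Zariski
general'' for ten or more points, over all fields at once; for nine
points this is impossible.
Theorem~\ref{thm:many} lists the large configurations with a Mori dream
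blow up, again in every characteristic.

Our constants come from Noetherian arguments and are not explicit.
Moreover, we do not decide finite generation in the first case of the
alternative.

\tableofcontents

\section{Return sets}
\label{sec:return}

A \emph{mean} on a set is a finitely additive probability measure
defined on all subsets.
A group is \emph{amenable} if it has a right invariant mean.
Virtually solvable groups are amenable, and amenable groups have no
free subgroups; here and below, free subgroups are meant to be
non-abelian.
By~\cite{Ti}, a subgroup of $\GL_\varrho(\ZZ)$ without free subgroups
is virtually solvable.

\begin{setting}
\label{set:return}
Let a group $W$ act from the right by homeomorphisms on a topological
space $\MM$, and let $U \subseteq \MM$ be a Noetherian open subset.
The stabilizer and the \emph{return set} of $A \subseteq \MM$ are
$$
W_A := \{w \in W;\ Aw = A\},
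\qquad
\Omega_U(A) := \{w \in W;\ Aw \cap U \ne \emptyset\}.
$$
The return set is a union of cosets $W_A w$.
We call $A$ \emph{thin} if there are only finitely many of these cosets
and $W_A$ is amenable.
Translates of thin sets are thin.
For points, we use the same notation and terminology.
\end{setting}

\begin{theorem}
\label{thm:thin}
In Setting~\ref{set:return}, every set $\Sigma \subseteq U$ of thin
points is covered by finitely many thin irreducible closed subsets
of $\MM$.
\end{theorem}

\begin{lemma}
\label{lem:mean}
For every thin point $x \in U$ there is a mean $m_x$ on $\Omega_U(x)$
such that $m_x(Ag) = m_x(A)$ holds whenever $g \in W$ and
$A, Ag \subseteq \Omega_U(x)$.
\end{lemma}

\begin{proof}
Transport a right invariant mean from $W_x$ to each coset $W_x w$ by
right multiplication with $w$.
The result does not depend on the representative $w$.
Hence right multiplication by any $g \in W$ takes the mean of a coset
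to the mean of the image coset.
Let $m_x$ be the average over the finitely many cosets
in $\Omega_U(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
The Noetherian space $\Sigma$ has finitely many irreducible components,
so we may assume that it is irreducible.
Then there is an ultrafilter $\mathcal{U}$ on $\Sigma$ containing all
non-empty open subsets. Every member of $\mathcal{U}$ is dense
in $\Sigma$.
Let $W$ act on $\Sigma \times W$ by right multiplication and consider
the equivariant map
$\pi \colon \Sigma \times W \to \MM$, $(x,w) \mapsto xw$.
We define means on $\Sigma \times W$ and on $\MM$ by
$$
m(A) := \lim_{x \to \mathcal{U}}
m_x\bigl(\{w \in \Omega_U(x);\ (x,w) \in A\}\bigr),
\qquad
\mu(B) := m(\pi^{-1}(B)).
$$
Then $\mu(U) = 1$, and Lemma~\ref{lem:mean} gives
\begin{equation}
\label{eq:inv}
m(Ag) = m(A) \ \text{ if } A, Ag \subseteq \pi^{-1}(U),
\qquad
\mu(Bg) = \mu(B) \ \text{ if } B, Bg \subseteq U.
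\end{equation}

Choose a minimal closed subset $Z_0$ of $U$ with $c := \mu(Z_0) > 0$.
By minimality it is irreducible, and so is its closure
$Z \subseteq \MM$.
We have $\mu(Z) = c$. Again by minimality, every non-dense subset of
$Z$ is a null set for $\mu$.

First we show that $\Omega_U(Z)$ consists of finitely many cosets.
For $w \in \Omega_U(Z)$, the set $V_w := Z \cap U \cap Uw^{-1}$ is open
and non-empty in $Z$.
Thus $\mu(V_w w) = \mu(V_w) = c$.
Consider $w, w' \in \Omega_U(Z)$ with $Zw \ne Zw'$, say
$Zw \not\subseteq Zw'$.
Then $V_w \cap Zw'w^{-1}$ is not dense in $Z$.
By~\eqref{eq:inv}, its translate $V_w w \cap Zw'$ is a null set, and
hence so is $V_w w \cap V_{w'} w'$.
Consequently, there are at most $1/c$ different sets $Zw$ with
$w \in \Omega_U(Z)$.

Next we show that $W_Z$ is amenable.
For $g \in W_Z$, both $V_g$ and $V_g g$ are open and non-empty in $Z$.
So every $A \subseteq \pi^{-1}(Z)$ satisfies
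$$
m(A) \ = \ m(A \cap \pi^{-1}(V_g))
\ = \ m(Ag \cap \pi^{-1}(V_g g)) \ = \ m(Ag).
$$
The group $W_Z$ acts freely on $\pi^{-1}(Z)$.
If $R$ is a set of representatives for its orbits, then
$B \mapsto m(RB)/c$ is a right invariant mean on $W_Z$.
Altogether, $Z$ is thin.

Finally, let $\Sigma'$ be the set of $x \in \Sigma$ whose orbit
meets $Z$.
Since $c > 0$, it belongs to $\mathcal{U}$ and thus is dense
in $\Sigma$.
Each $x \in \Sigma'$ lies in a translate $Zv$, and $x \in U$ implies
$v \in \Omega_U(Z)$.
There are only finitely many such translates and they are closed.
As $\Sigma$ is irreducible, one of them contains $\Sigma$.
\end{proof}

\section{Marked varieties}
\label{sec:marked}

Varieties are defined over algebraically closed fields of arbitrary
characteristic.
We call a smooth projective variety $X$ \emph{admissible} if
$H^1(X,\OO_X)$ and $H^2(X,\OO_X)$ vanish and $\Pic(X)$ is torsion free.
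Then $\Pic(X)$ is a lattice, and linear and numerical equivalence agree.
We write $\Aut^*(X) \subseteq \GL(\Pic(X))$ for the group of pull back
maps of automorphisms.

\begin{setting}
\label{set:marked}
Fix $\Lambda := \ZZ^\varrho$ and set $W := \GL(\Lambda)$.
A \emph{marked variety} is an admissible $X$ with an isomorphism
$\phi \colon \Lambda \to \Pic(X)$.
Let $\MM$ be the set of marked varieties, where two are identified if
they become isomorphic over a common extension of their ground fields.
A point of $\MM$ is \emph{finite} if it is given by a variety over
some $\Fbar$.

A \emph{family} is a smooth projective morphism $\mathcal{X} \to T$,
with $T$ of finite type over $\ZZ$, together with a homomorphism
$\Lambda \to \Pic(\mathcal{X})$ that makes every geometric fiber a
marked variety.
Each family defines a map $T \to \MM$, and we give $\MM$ the finest
topology for which all these maps are continuous.
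Then $W$ acts on $\MM$ by homeomorphisms via
$(X,\phi)w := (X,\phi \circ w)$.
For $x = (X,\phi)$, set
$$
\Gamma_x := \phi^{-1} \Aut^*(X) \phi \ \subseteq \ W_x,
\qquad
\chi_x \colon \Lambda \to \ZZ, \quad a \mapsto \chi(X,\phi(a)).
$$
We call $x$, and also $X$, \emph{wild} if the closure of $x$ contains a
finite point $y$ such that $\Gamma_y$ has a free subgroup.
Otherwise we call them \emph{tame}.
This does not depend on the marking.
\end{setting}

The map $x \mapsto \chi_x$ is locally constant, and for each
$a \in \Lambda$ the points with $\phi(a)$ ample form an open set.
Indeed, both statements hold in every family.

\begin{theorem}
\label{thm:open}
Consider Setting~\ref{set:marked}.
\begin{enumerate}
\item[(i)]
The wild points form an open subset of $\MM$.
\item[(ii)]
For every Noetherian open $U \subseteq \MM$ there are virtually solvable
subgroups $G_1, \ldots, G_s \subseteq W$ and a finite set
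$\Phi \subseteq W$ with the following property: for each tame $x \in U$
there is a $j$ such that $\Omega_U(x) \subseteq G_j \Phi$ and $G_j$
preserves $\chi_x$.
\item[(iii)]
If $\Aut^*(X)$ has a free subgroup, then $X$ is wild.
Over $\Fbar$, the converse holds.
\item[(iv)]
If $X$ is wild, then its nef cone is not rational polyhedral.
In particular, $\mathcal{R}(X)$ is not finitely generated.
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{lem:moduli}
Consider Setting~\ref{set:marked} and let $x \in \MM$.
\begin{enumerate}
\item[(i)]
The point $x$ is the geometric generic fiber of a family with integral
base.
\item[(ii)]
The point $x$ has a Noetherian open neighborhood.
\item[(iii)]
If $x$ is finite and $U \subseteq \MM$ is Noetherian and open, then
$\Omega_U(x)$ is a finite union of cosets $\Gamma_x w$.
In particular, $\Gamma_x$ has finite index in $W_x$.
\end{enumerate}
\end{lemma}

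\begin{proof}
Let $\mathcal{X} \to T$ be smooth and projective with connected
geometric fibers, where $T$ is of finite type over $\ZZ$, and let
$\Lambda \to \Pic(\mathcal{X})$ be any homomorphism.
We claim that the geometric fibers that are marked varieties lie over
an open subset of $T$.
By semicontinuity, we may assume $H^1(\OO) = H^2(\OO) = 0$ on all
fibers.
Consider the base change to a complete discrete valuation ring with
algebraically closed residue field.
By deformation theory and Grothendieck's existence theorem, line bundles
on the special fiber extend uniquely to the total space.
By smoothness, the same holds for line bundles on the generic fiber.
As this persists under finite extensions of the ring, the specialization
map between the Picard groups of the geometric fibers is an isomorphism.
Hence the locus in question is a union of connected components of $T$.
This proves the claim, and~(i) follows by spreading out.

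We prove~(ii). Let $x = (X,\phi)$ and let $e_1, \ldots, e_\varrho$ be
the standard basis of $\Lambda$.
Choose $a_0 \in \Lambda$ such that, with $a_i := a_0 + e_i$, all of
$\phi(a_0), \ldots, \phi(a_\varrho)$ are very ample and have no higher
cohomology.
The points $x'$ with the same property and with $\chi_{x'} = \chi_x$
form an open neighborhood $U'$ of $x$.
The corresponding varieties are embedded by these line bundles into a
fixed product $\PP_{N_0} \times \cdots \times \PP_{N_\varrho}$, with a
fixed Hilbert polynomial.
On the universal subscheme over the Hilbert scheme, send $e_i$ to
$\mathrm{pr}_i^*\OO(1) \otimes \mathrm{pr}_0^*\OO(-1)$.
By the claim, we obtain a family over an open subscheme $T'$ of the
Hilbert scheme whose image in $\MM$ contains $U'$.
Continuous images and subspaces of Noetherian spaces are Noetherian, so
$U'$ is Noetherian.

We turn to~(iii). Since $U$ is covered by finitely many sets of the
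form $U'$, we may assume $U = U'$.
The variety $X$ and a basis of $\Pic(X)$ are defined over some $\FF_q$.
Thus each $w \in \Omega_{U}(x)$ yields a point of the finite set
$T'(\FF_q)$ whose fiber is isomorphic over $\Fbar$ to $(X,\phi w)$.
If $w$ and $w'$ yield the same point, then $w' \in \Gamma_x w$.
For the last assertion, note that $W_x \subseteq \Omega_U(x)$ if
$x \in U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Let $\Sigma \subseteq \MM$ be the set of finite points $y$ with
$\Gamma_y$ virtually solvable, and let $\overline{\Sigma}$ be its
closure.
Consider a Noetherian open $U \subseteq \MM$.
By Lemma~\ref{lem:moduli}~(iii), the points of $\Sigma \cap U$ are thin.
Theorem~\ref{thm:thin} provides thin irreducible closed sets
$Z_1, \ldots, Z_s$ that cover $\Sigma \cap U$ and hence also
$\overline{\Sigma} \cap U$.
Their stabilizers $G_j$ are amenable and thus virtually solvable.
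For a suitable finite $\Phi \subseteq W$ we have
\begin{equation}
\label{eq:cover}
\Omega_U(x) \ \subseteq \ \Omega_U(Z_j) \ \subseteq \ G_j \Phi
\qquad \text{for all } x \in Z_j.
\end{equation}
Moreover, $x \mapsto \chi_x$ is constant on the irreducible set $Z_j$.
So $\chi_x \circ g = \chi_{xg} = \chi_x$ holds for $x \in Z_j$ and
$g \in G_j$.

To obtain~(i) and~(ii), it remains to show that $\overline{\Sigma}$ is
the set of tame points.
Let $x \in \overline{\Sigma}$ and choose $U$ containing $x$.
Then~\eqref{eq:cover} gives $W_x \subseteq G_j\Phi$ for some $j$.
Hence $W_x \cap G_j$ has finite index in $W_x$, and $W_x$ is virtually
solvable.
The same applies to every point in the closure of $x$, so $x$ is tame.
Conversely, let $x \notin \overline{\Sigma}$ and take a family as in
Lemma~\ref{lem:moduli}~(i).
The inverse image of $\MM \setminus \overline{\Sigma}$ in its base is
open and non-empty, so it contains a point with finite residue field.
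This gives a finite point $y \notin \Sigma$ in the closure of $x$.
By~\cite{Ti}, the group $\Gamma_y$ has a free subgroup, and $x$ is wild.

Assertion~(iii) follows as well: tame points have virtually solvable
stabilizers, and a wild finite point does not belong to $\Sigma$.

We prove~(iv). Let $y$ be a point in the closure of $x = (X,\phi)$ with
$\Gamma_y$ infinite.
The classes that are ample at $y$ generate $\Lambda$, so one of them
has an infinite $\Gamma_y$-orbit.
All members of this orbit are ample at $y$ and hence at $x$.
Thus $X$ has infinitely many ample line bundles $L$ with the same
degree $L^d$, where $d = \dim(X)$.
Suppose that the nef cone is cut out by finitely many integral linear
inequalities, and fix an ample class $A$.
Then there is an $\varepsilon > 0$ such that $L - \varepsilon A$ is nef
for every ample line bundle $L$.
We obtain $L^d \ge \varepsilon^{d-1} L \cdot A^{d-1}$, which leaves only
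finitely many $L$ of a given degree, a contradiction.
For the statement on the Cox ring, see~\cite{HuKe}.
\end{proof}

\begin{corollary}
\label{cor:dense}
Consider a family with irreducible base $T$.
Either all fibers are tame, or the wild ones form a dense open subset
of $T$.
In particular, if the Mori dream fibers are Zariski dense, then all
fibers are tame.
\end{corollary}

\begin{remark}
The corollary also holds if the base is a variety over a field, because
then the family is pulled back from one of finite type over $\ZZ$.
Applied to a ring of $S$-integers, it gives a dichotomy for the
reductions $X_{\mathfrak{p}}$ of an admissible variety over a number
field. Either $\Aut^*(X_{\mathfrak{p}})$ is virtually solvable for almost
all $\mathfrak{p}$, or it has a free subgroup for almost
all $\mathfrak{p}$.
\end{remark}

\section{Smooth rational surfaces}
\label{sec:surfaces}

Let $X$ be a smooth projective rational surface of Picard number
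$\varrho$. Then $X$ is admissible.
By a \emph{ruling} we mean the fiber class of a morphism $X \to \PP_1$
with general fiber $\PP_1$.
It is a standard consequence of Riemann--Roch that the rulings are
exactly the nef classes $F \in \Pic(X)$ with
$$
F^2 \ = \ 0, \qquad\qquad K_X \cdot F \ = \ -2.
$$
Rulings are primitive vectors.
The isotropic rays of the closed positive cone of $X$ form a sphere.
A \emph{limit ray} of $X$ is an accumulation point, in this sphere, of
the rays spanned by rulings.
Isometries of $\Pic(X)$ are assumed to preserve the positive cone.

\begin{theorem}
\label{thm:alt}
Let $X$ be a smooth projective rational surface over an algebraically
closed field.
\begin{enumerate}
\item[(i)]
If $X$ is tame, then its rulings lie in finitely many orbits of a
virtually abelian group of isometries of $\Pic(X)$, and $X$ has at most
two limit rays.
\item[(ii)]
If $X$ is wild, then its rulings contain an orbit of a non-abelian free
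group of isometries of $\Pic(X)$, and $X$ has uncountably many limit
rays.
\end{enumerate}
In particular, having at least three limit rays is an open condition in
families of smooth rational surfaces.
Over $\Fbar$, it holds if and only if $\Aut^*(X)$ has a free subgroup.
\end{theorem}

We will use the following facts, see~\cite[Chapters~5 and~12]{Ra}.
A group $G$ of isometries of $\Pic(X)$ acts discretely on the associated
hyperbolic space and has a limit set $L(G)$ in the boundary sphere.
The orbits of $G$ in this sphere accumulate only at points of $L(G)$.
If $G$ has no free subgroup, then $G$ is virtually abelian and $L(G)$
has at most two points.
Otherwise, $L(G)$ is uncountable and lies in the closure of every orbit.

\begin{lemma}
\label{lem:bounded}
Given $\varrho \ge 2$ and $h \ge 0$, there are a Noetherian open
$U \subseteq \MM$ and an $f \in \Lambda$ with the following property.
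If $F$ is a ruling of a smooth rational surface $X$ of Picard number
$\varrho$ with $h^0(-K_X) \le h$, then $X$ has a marking $\psi$ with
$(X,\psi) \in U$ and $\psi(f) = F$.
\end{lemma}

\begin{proof}
Contracting curves in the fibers, we present $X$ as an iterated blow up
of a Hirzebruch surface $\FF_a$ at $\varrho - 2$ points.
Let $S$ be the pull back of a section of self-intersection $-a$ and let
$E_i$ be the total exceptional divisors. Then
$$
-K_X \ = \ 2S + (a + 4 - \varrho)F + \sum_{i=1}^{\varrho-2} (F - E_i),
$$
and each $F - E_i$ is effective.
Hence $h \ge a + 5 - \varrho$, so $a$ is bounded.
For fixed $a$, the iterated blow ups, marked by $F, S, E_i$, all occur
in one family.
To construct it, start with $\FF_a$ over $\ZZ$ and repeatedly replace
$\mathcal{X} \to T$ with the blow up of
$\mathcal{X} \times_T \mathcal{X}$ along the diagonal, regarded as a
family over $\mathcal{X}$.
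The images in $\MM$ of these finitely many families are quasicompact.
By Lemma~\ref{lem:moduli}~(ii), they lie in a Noetherian open set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
The plane is tame and has no rulings, so let $\varrho \ge 2$.
Take $U$ and $f$ as in Lemma~\ref{lem:bounded} for $h = h^0(-K_X)$, and
fix a marking with $x = (X,\phi) \in U$.
By Riemann--Roch, $\chi_x$ determines the intersection form and the
canonical class.

We prove~(i). Every ruling is of the form $\phi(wf)$ with
$w \in \Omega_U(x)$: take $w = \phi^{-1}\psi$ with $\psi$ as in the
lemma.
Theorem~\ref{thm:open}~(ii) shows that the rulings lie in
$\phi(G_j \Phi f)$, where $G_j$ is virtually solvable and preserves the
intersection form.
Passing to a subgroup of index at most two and enlarging $\Phi$, we may
assume that $G_j$ preserves the positive cone.
Then $G_j$ is virtually abelian, and all limit rays of $X$ belong to its
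limit set, which has at most two points.

We prove~(ii). The construction in Lemma~\ref{lem:bounded} realizes $x$
as the geometric generic fiber of a family of rational surfaces with
integral base.
By Theorem~\ref{thm:open}~(i) and~(iii), some fiber $y$ over a closed
point has a free subgroup $G \subseteq \Gamma_y$.
Let $b \in \Lambda$ be a ruling at $y$. Then so are all members of $Gb$.
Since ampleness is open, classes that are nef at $y$ are nef at $x$.
Together with $\chi_x = \chi_y$, this shows that $\phi(Gb)$ consists of
rulings of $X$.
The closure of their rays contains the uncountable limit set of $G$.

The last assertions now follow from Theorem~\ref{thm:open}~(i)
and~(iii).
\end{proof}

\begin{remark}
The limit rays are also the accumulation rays of the exceptional curves
that occur as components of reducible fibers of rulings.
Indeed, the number, the multiplicities and the self-intersections of
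the components of such a fiber are bounded in terms of $\varrho$.
So the degree of a ruling with respect to an ample class tends to
infinity if and only if that of some component does.
The two limiting rays are then isotropic and orthogonal, hence equal.
\end{remark}

\section{Certificates}
\label{sec:cert}

We give two ways of recognizing a wild surface from finitely many data.
If $X \to \PP_2$ is a sequence of blow ups and $H$ is the pull back of a
line, then the \emph{degree} of a ruling $F$ is $H \cdot F$.

\begin{theorem}
\label{thm:three}
For every $n \ge 1$ and $\varepsilon > 0$ there is a $d_0$, independent
of the ground field, with the following property.
Let $X$ be a blow up of $\PP_2$ at $n$ points, possibly infinitely near,
that has rulings $F_1, F_2, F_3$ of degrees $d_1, d_2, d_3 \ge d_0$ with
$$
F_i \cdot F_j \ \ge \ \varepsilon\, d_i d_j
\qquad \text{for all } i \ne j.
$$
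Then $X$ is wild. In particular, $X$ has infinitely many rulings and
$\mathcal{R}(X)$ is not finitely generated.
\end{theorem}

\begin{proof}
All these surfaces have $h^0(-K_X) \le 10$.
Take $U$ and $f$ from Lemma~\ref{lem:bounded} with $\varrho = n+1$ and
$h = 10$.
Enlarge $U$ so that it contains the family of all $n$-fold blow ups of
$\PP_2$ with their standard markings $H, E_1, \ldots, E_n$, and use
these markings to identify $\Pic(X)$ with $\Lambda$.
As in the proof of Theorem~\ref{thm:alt}~(i), there are finitely many
virtually abelian isometry groups $G_j$ and a finite set $\Phi$ such
that the rulings of any tame $X$ lie in one of the sets
$$
R_j \ := \ \{v \in G_j \Phi f;\ v^2 = 0,\ H \cdot v > 0\}.
$$
Represent isotropic rays by vectors of degree one.
Around each of the at most two points of $L(G_j)$, choose a neighborhood
in which any two such vectors have product less than $\varepsilon$.
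The elements of $R_j$ are primitive, and all but finitely many of their
rays lie in these neighborhoods.
Let $d_0$ exceed the degrees of the exceptions for all $j$.
If $X$ were tame, two of the $F_i$ would lie in the same neighborhood,
contrary to the assumption.
\end{proof}

Conversely, every wild blow up of the plane has such triples of
arbitrarily large degrees for some fixed $\varepsilon > 0$.
The second test involves no unknown constant.
Recall that an isometry is \emph{loxodromic} if it has a real eigenvalue
greater than one. It then fixes exactly two isotropic rays.

\begin{algorithm}[CertifyWild]
\label{algo:wild}
\emph{Input:} a finitely generated integral $\ZZ$-algebra $A$ and an
iterated blow up of $\PP_2$ or $\FF_a$ over $A$ along sections, with
geometric generic fiber $X$.
\begin{itemize}
\item
Enumerate all triples consisting of a homomorphism from $A$ to a finite
field and two automorphisms $g_1, g_2$ of the corresponding fiber.
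\item
For each triple, compute the matrices of $g_1^*$ and $g_2^*$ on the
Picard group.
\item
If both are loxodromic and their four fixed isotropic rays are
distinct, return the triple.
\end{itemize}
\emph{Output (if provided):} a triple is returned if and only if $X$ has
at least three limit rays.
In this case, $\mathcal{R}(X)$ is not finitely generated, and the same
holds for all fibers over a dense open subset of $\Spec A$.
\end{algorithm}

\begin{proof}
A discrete group of hyperbolic isometries contains a pair as in the
third step if and only if it has a free subgroup.
So the algorithm stops if and only if $\Aut^*$ has a free subgroup for
the geometric fiber over some closed point of $\Spec A$.
By Theorem~\ref{thm:open}, this means that $X$ is wild.
Now apply Theorems~\ref{thm:open} and~\ref{thm:alt}.
\end{proof}

\begin{remark}
In characteristic zero, one can run Algorithm~\ref{algo:wild} in
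parallel with~\cite[Algorithm~5.6]{HKL}, applied to the successive blow
ups. One of the two stops, unless $X$ is a tame surface that is not a
Mori dream surface.
Such surfaces exist, see Example~\ref{ex:nine}.
\end{remark}

\section{Point configurations}
\label{sec:points}

Let $\mathrm{Conf}_n \subseteq \PP_2^n$ be the scheme over $\ZZ$ of
$n$-tuples of distinct points.
We call a configuration tame or wild if its blow up is so.

\begin{theorem}
\label{thm:ten}
For $n \ge 10$, the wild configurations form an open subscheme of
$\mathrm{Conf}_n$ that is dense in every fiber over $\Spec \ZZ$.
None of their blow ups is a Mori dream surface, and those defined over
$\Fbar$ carry a non-abelian free group of automorphisms.
\end{theorem}

\begin{example}
\label{ex:nine}
For nine points the statement fails.
Limit rays are isotropic and orthogonal to $K_X$. So for $K_X^2 = 0$
only the ray of $-K_X$ can occur, and $X$ is tame.
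For very general points, $X$ is not a Mori dream surface~\cite{Na}.
On the other hand, take a smooth cubic with a flex as origin, and nine
distinct points with non-zero sum in a subgroup of large prime order.
Their blow up is a genus one fibration whose fiber components span a
sublattice of rank nine, and hence a Mori dream surface~\cite{ArLa}.
These configurations are Zariski dense.
\end{example}

A \emph{diagonal point} of four points, no three of them collinear, is
the intersection of the line through two of them with the line through
the other two.

\begin{theorem}
\label{thm:many}
There is an $n_0$ with the following property.
Let $\KK$ be any algebraically closed field and $X$ the blow up of
$\PP_2$ at a set $S$ of at least $n_0$ distinct points.
Then the following statements are equivalent.
\begin{enumerate}
\item[(i)] The surface $X$ is a Mori dream surface.
\item[(ii)] The surface $X$ is tame.
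\item[(iii)] The set $S$ lies in the union of a conic and a point, or in
the union of a line, four points with no three collinear, and one of
their diagonal points.
\item[(iv)] The class $-K_X$ is big.
\end{enumerate}
Here the conic may be reducible.
For $\KK = \Fbar$, the statements hold if and only if $\Aut^*(X)$ has no
free subgroup.
\end{theorem}

\begin{lemma}
\label{lem:generic}
Let $V$ be a smooth rational surface over $\KK$ with
$K_V^2 = d \ge 3$.
Let $B_0, \ldots, B_d \subseteq V$ be irreducible curves, not
necessarily distinct, with $B_0 = B_1 = B_2 = B_3$.
Let $(p_0, \ldots, p_d)$ be the geometric generic point of
$B_0 \times \cdots \times B_d$.
If the blow up $Y$ of $V$ at $p_1, \ldots, p_d$ has nef anticanonical
class, then the blow up of $V$ at $p_0, \ldots, p_d$ is wild.
\end{lemma}

\begin{proof}
Set $u := -K_Y$, $r := E_1 - E_2$ and $r' := E_2 - E_3$.
We have $u^2 = 0$, and by adjunction all negative curves on $Y$ are
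$(-1)$-curves or $(-2)$-curves.

We claim that every $(-2)$-curve $C$ satisfies $C \cdot r = 0$.
The permutations of $p_1, p_2, p_3$ are induced by automorphisms of the
ground field over $\KK$.
So $C' := C + (C \cdot r)r$ is again the class of a $(-2)$-curve.
If $C \cdot r = \pm 1$, then $C' \ne C$ and $C \cdot C' = -1$, which is
impossible.
In the same way, $C \cdot r' \ne \pm 1$.
The form on $u^\perp$ is negative semidefinite with kernel spanned
by $u$.
Hence $|C \cdot r| \le 2$, and equality implies $C \equiv \pm r$
modulo $u$.
This would give $C \cdot r' = \pm 1$, so the claim follows.

For $k \in \ZZ$, consider the isometry
$$
\tau_k(D) \ := \ D + k (D \cdot u)\, r
+ \bigl(k^2 (D \cdot u) - k (D \cdot r)\bigr)\, u
$$
of $\Pic(Y)$. It fixes $K_Y$ and, by the claim, all $(-2)$-curves.
If $E$ is a $(-1)$-curve, then $e := \tau_k^{-1}(E)$ satisfies
$\chi(e) = 1$ and $(K_Y - e) \cdot u < 0$, so $e$ is effective.
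Therefore, for a ruling $F$, the class $\tau_k(F)$ lies in the closed
positive cone and is non-negative on all negative curves.
Thus it is nef and hence a ruling.
As $F \cdot u = 2$, we have $\tau_k(F)/2k^2 \to u$, so $u$ spans a limit
ray of $Y$.

By symmetry, we may omit any one of $p_0, \ldots, p_3$ in place
of $p_0$.
Pulling back, we obtain four different limit rays on the blow up at all
the points, and Theorem~\ref{thm:alt} applies.
\end{proof}

\begin{lemma}
\label{lem:curve}
The blow up of $\PP_2$ at ten generic points of an irreducible curve of
degree at least three is wild.
\end{lemma}

\begin{proof}
Among nine generic points $p_1, \ldots, p_9$ of the curve, no three lie
on a line and no six on a conic.
So every cubic through them is irreducible and reduced.
If one such cubic were singular at $p_1$, then by symmetry another one
would be singular at $p_2$. These two would be different and have
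intersection number at least eleven.
Thus $-K_Y$ is the class of an irreducible curve of self-intersection
zero, and Lemma~\ref{lem:generic} applies with $V = \PP_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ten}]
Rulings and limit rays pull back under blow ups, so blowing up preserves
wildness.
By Lemma~\ref{lem:curve}, wild configurations of $n \ge 10$ points exist
in every characteristic.
The fibers of $\mathrm{Conf}_n$ are irreducible, and
Theorem~\ref{thm:open} gives the assertions.
\end{proof}

\begin{lemma}
\label{lem:closed}
Let $C \subseteq \PP_2$ be an infinite closed subset over $\KK$.
Suppose that all configurations on $C$, over all extensions of $\KK$,
are tame.
Then $C$ lies in one of the two unions of
Theorem~\ref{thm:many}~(iii).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:curve}, the set $C$ is the disjoint union of a finite
set $T$ and a curve $B$ whose components are lines and conics.
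We apply Lemma~\ref{lem:generic} in the following form.
Suppose that $-K_V$ is the class of a reduced curve, and put
$-K_V \cdot B'$ generic points on each component $B'$.
Then $-K_Y$ is a sum of curves orthogonal to $K_Y$ and thus is nef.

If $B$ has degree at least three, take $V = \PP_2$ and a reduced cubic
in $B$. This gives a wild configuration, with three points on each line
and six on a conic, plus one more.
If $B$ has degree two and $T$ contains two points, blow these up and
contract the line through them.
On the resulting $V = \PP_1 \times \PP_1$, the image of $B$ is
anticanonical and its components have anticanonical degree four or
eight. Again we get a wild configuration.
So we may assume that $B$ is a line.
Then $T$ contains none of the following.
\begin{itemize}
\item[(a)]
Five points, no three of them collinear.
Otherwise blow them up and contract their conic.
Then $K_V^2 = 5$ and the image of $B$ is anticanonical.
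\item[(b)]
Three points on a line $L_1$ and two on another line $L_2$, all
different from $L_1 \cap L_2$.
Otherwise blow them up and contract first $L_2$ and then $L_1$.
Then $K_V^2 = 6$ and the image of $B$ is anticanonical.
\item[(c)]
The six intersection points of four lines $L_i$, no three of them
concurrent.
Otherwise let $V$ be their blow up and put three generic points on $B$.
Then $-2K_Y = 2B + L_1 + \cdots + L_4$, and all five strict transforms
are orthogonal to $K_Y$. So $-K_Y$ is nef.
\end{itemize}

If $T$ lies in the union of a line and a point, we are done.
So assume that every line misses at least two points of $T$.
If $|T| \le 4$, then $T$ consists of four points with no three
collinear, and we are done as well.
Let $|T| \ge 5$. By~(a), some line contains three points of $T$.
Let $L$ be any such line and let $s,t \in T \setminus L$ be distinct.
By~(b), the line $L$ contains exactly three points of $T$, and one of
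them is collinear with $s$ and $t$.
For $|T| = 5$, this describes four points and a diagonal point.
For $|T| \ge 6$, take three points of $T \setminus L$.
They are not collinear, since their line would contain four points
of $T$.
So the three lines they span, together with $L$, give
configuration~(c), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
The implication ``(i)$\Rightarrow$(ii)'' is Theorem~\ref{thm:open}~(iv).
The implication ``(iv)$\Rightarrow$(i)'' is the main result
of~\cite{TVV}, which holds for all smooth projective rational surfaces
over an algebraically closed field.
The last assertion is Theorem~\ref{thm:open}~(iii).

We prove ``(iii)$\Rightarrow$(iv)''.
Since bigness is preserved by birational push forward, we may add the
distinguished points to $S$.
If $N$ is nef and effective, $D$ is effective and $N \cdot D > 0$, then
$N + \varepsilon D$ has positive square for small $\varepsilon > 0$, so
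$N + D$ is big.
For a conic and a point $t$, we have $-K_X = N + D$ with
$$
N = H - E_t, \qquad D = 2H - \sum_{s \ne t} E_s, \qquad N \cdot D = 2.
$$
For four points $t_1, \ldots, t_4$ with diagonal point $v$ and further
collinear points $s$, we have $-2K_X = N + D$ with
$$
N = 2H - \sum_i E_{t_i}, \qquad
D = (N - 2E_v) + 2\Bigl(H - \sum_s E_s\Bigr), \qquad N \cdot D = 4.
$$

It remains to find $n_0$ such that ``(ii)$\Rightarrow$(iii)'' holds.
Otherwise there are tame sets $S_i \subseteq \PP_2(\KK_i)$
violating~(iii) with $|S_i| \to \infty$.
Their subsets are tame as well.
Let $\KK$ and $S \subseteq \PP_2(\KK)$ be the ultraproducts of the
$\KK_i$ and the $S_i$ with respect to a non-principal ultrafilter.
Then $\KK$ is algebraically closed and $S$ is infinite.
By Theorem~\ref{thm:open}~(i), the tame locus in $\mathrm{Conf}_m$ is
cut out by finitely many polynomials with integer coefficients.
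So {\L}o\'s's theorem shows that every finite subset of $S$ is tame.

Let $C$ be the Zariski closure of $S$.
Since $S^m$ is dense in $C^m$ and the tame locus is closed,
Lemma~\ref{lem:closed} applies to $C$.
Hence $S$ lies in one of the unions of~(iii).
This is a first order property of the pair $(\KK,S)$, so it holds for
some $S_i$, a contradiction.
\end{proof}

\end{document}
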